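\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bB}{{\mathbf B}}

\title{\bf Periodic orbits of $C^\infty$-diffeomorphisms of simply connected manifolds: at most linear growth in every isotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a smooth map of a closed manifold. Shub and Sullivan showed that $f$ has infinitely many periodic points when the Lefschetz numbers of its iterates are unbounded, and asked whether the number of periodic points must grow at least at the exponential rate of these numbers. We show that the answer is negative even for $C^\infty$-diffeomorphisms. More precisely, every diffeomorphism of a closed simply connected manifold of dimension $m\geq 35$ is isotopic to a $C^\infty$-diffeomorphism with at most $2m$ periodic orbits of each period. As an application, every such isotopy class contains a diffeomorphism without horseshoes.
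\end{abstract}

\section{Introduction.}

Let $M$ be a closed manifold and $f:M\to M$ a continuous map. Write $N_n(f)$ for the number of fixed points of $f^n$ and $L(f^n)$ for its Lefschetz number. When $N_n(f)$ is finite, $L(f^n)$ is the sum of the indices of these points. What the Lefschetz numbers say about periodic points thus depends on how large the indices of iterates can be. Le Calvez, Ruiz del Portal and Salazar \cite{LRS} studied fixed points of homeomorphisms that are isolated invariant sets: the sequence of indices is periodic in dimension $3$ and may grow exponentially in dimension $4$. For $C^1$-maps, Shub and Sullivan \cite{SS1} proved that the sequence is always bounded, so that unbounded Lefschetz numbers force infinitely many periodic points. They asked (see also \cite{Sh}) whether smooth maps satisfy the {\em growth rate inequality}
\begin{equation}\label{gri}
\limsup_{n\to\infty}\frac1n\log N_n(f)\ \geq\ \limsup_{n\to\infty}\frac1n\log|L(f^n)|.
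\end{equation}

Babenko and Bogatyi \cite{BB} proved that, for a smooth map with unbounded Lefschetz numbers, the number of periodic orbits of period at most $n$ grows at least linearly. Graff and Jezierski \cite{GJ} showed that on a simply connected manifold of dimension at least $3$ a map is homotopic to a $C^1$-map with few periodic points up to any given period. Their map depends on that period, so it does not decide (\ref{gri}). The inequality holds for several classes of maps of spheres (see \cite{PS}, \cite{BH} and the survey \cite{X}), and it has recently been proved for all $C^1$-maps of $S^2$ \cite{S2}.

The companion of (\ref{gri}) is the entropy conjecture, which fails for $C^1$-maps \cite{O} but holds in class $C^\infty$ by Yomdin's theorem \cite{Y}. One could therefore expect (\ref{gri}) to hold in class $C^\infty$, at least for diffeomorphisms. Our main theorem says that, on simply connected manifolds of high dimension, no isotopy class forces more periodic orbits than the order of growth found in \cite{BB}.

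\begin{Thm}
Let $M$ be a closed simply connected $C^\infty$-manifold of dimension $m\geq35$. Every $C^\infty$-diffeomorphism of $M$ is isotopic to a $C^\infty$-diffeomorphism that has at most $2m$ periodic orbits of least period $n$, for every $n\geq1$.
\end{Thm}

Such a diffeomorphism has at most $2mn$ orbits of period at most $n$, and $N_n(f)\leq 2mn(1+\log n)$. Consider the unit quaternions $S^3$ and the diffeomorphism $(p,q)\mapsto(p^2q,pq)$ of $S^3\times S^3$. Theorem 1, applied to the product of six copies, gives the following.

\begin{Cor}
There is a $C^\infty$-diffeomorphism $f$ of $(S^3)^{12}$ such that, for every $n\geq1$,
\[
L(f^n)=\Big(2-\big(\tfrac{3+\sqrt5}2\big)^n-\big(\tfrac{3-\sqrt5}2\big)^n\Big)^6,\qquad N_n(f)\leq72\,n(1+\log n).
\]
In particular {\rm(\ref{gri})} fails for $C^\infty$-diffeomorphisms.
\end{Cor}

A transverse homoclinic orbit forces exponential growth of $N_n$. By Katok's theorem \cite{K}, so does a non-atomic ergodic measure without zero Lyapunov exponents. Hence:

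\begin{Cor}
Every isotopy class as in Theorem 1 contains a $C^\infty$-diffeomorphism that has no transverse homoclinic orbit, and whose non-atomic ergodic measures all have a zero exponent.
\end{Cor}

By Yomdin's theorem the entropy cannot be removed, so the proof has to separate it from the periodic orbits. We start with a diffeomorphism whose recurrent set consists of horseshoes. We detach the periodic orbits from each horseshoe one at a time, by period doubling, and carry all those of the same period to the same place. These infinitely many operations are performed along a path in one fixed finite-dimensional family of maps, whose parameters become coordinates on $M$. The path is complicated, but it can be encoded in an arbitrarily small perturbation, and this is why no smoothness is lost. A slow drift then destroys all the other periodic orbits. The drift was suggested by the radial homeomorphisms of \cite[Section 3]{LRS}.

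\subsection{Isolated invariant sets, continuations}

Smooth means $C^\infty$, and all diffeomorphisms are smooth. A {\em full orbit} of a map $F$ is a sequence $(w_i)_{i\in\Z}$ with $F(w_i)=w_{i+1}$. A compact set $S=F(S)$ is {\em isolated} if it contains every full orbit that lies in a certain neighborhood of $S$, called an isolating neighborhood. A {\em trapping region} is a compact set $T$ with $F(T)\subset{\rm int}(T)$. A {\em filtration} for a diffeomorphism of $M$ is a finite increasing sequence of trapping regions from $\emptyset$ to $M$. Its {\em pieces} are the maximal invariant sets of the successive differences.

Let $(F_y)$ be a smooth family of maps of a manifold $W$, and put $\cF(w,y)=(F_y(w),y)$. We call $y$ the {\em level} of $(w,y)$. A {\em continuation} over a compact interval $I$ is an isolated invariant set of $\cF$ in $W\times I$. Continuations with a common end slice can be concatenated.

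A {\em descending continuation} consists of levels $\nu_0>\nu_1>\cdots$ tending to $0$ and continuations $S_j$ over $[\nu_{j+1},\nu_j]$, with all slices in one compact subset of $W$. Writing $S=\bigcup S_j$, we require for every $j\geq1$:
\begin{itemize}
\item[(D1)] At the level $\nu_j$, the slice of $S_j$ is contained in the slice of $S_{j-1}$. The full orbits of the larger slice that are not contained in the smaller one are said to be {\em lost} at $\nu_j$.
\item[(D2)] There are $\nu>\nu_j$ and a continuous function $\ell:S\cap\{y\leq\nu\}\to[0,1]$ such that $\ell\circ\cF\leq\ell$, with strict inequality where $0<\ell<1$, and $\ell$ is not constant on any orbit lost at $\nu_j$.
\end{itemize}
The slice at $\nu_0$ is the {\em initial set}, and $K=\{w:(w,0)\in{\rm cl}(S)\}$ is the {\em limit set}.

\subsection{Affine horseshoes}

Let $D^u$ and $D^s$ be closed round balls of dimensions $u,s\geq2$, centered at the origin. Consider a finite directed graph in which every edge lies on a bi-infinite path. For each vertex $i$ take a copy $B_i$ of $D^u\times D^s$. For each edge $e$ from $i$ to $j$ take injective affine contractions $\alpha^u_e$, $\alpha^s_e$ of $D^u$, $D^s$ into their interiors. We require the sets $C_e=\alpha^u_e(D^u)\times D^s\subset B_i$ to be pairwise disjoint, and likewise the sets $D^u\times\alpha^s_e(D^s)\subset B_j$. The {\em model map} is given on $C_e$ by
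\[
(\alpha_e^u(x),v)\in B_i\ \longmapsto\ (x,\alpha^s_e(v))\in B_j .
\]
Its full orbits form an isolated invariant set, conjugate to the shift on bi-infinite paths.

An invariant set $\Lambda$ of a local diffeomorphism of an oriented manifold is an {\em affine horseshoe} if the germ of the map along $\Lambda$ is conjugate, by an orientation preserving diffeomorphism, to the germ of a model along its invariant set. It is {\em positive} if all the $\alpha^u_e$ preserve the orientation. After recoding the graph by long paths, the boxes $B_i$ may be regarded as subsets of any given neighborhood of $\Lambda$.

An absolute constant $\tau\in(0,1)$ is fixed in Section 2.1, and we put
\[
P(k,y)=\big((1+\tau)k,\ (1-\tau)y\big).
\]
Let $f$ be a diffeomorphism of a closed oriented manifold $M$, let $T_-\subset T_+$ be trapping regions, and let $\Lambda$ be the maximal invariant set of $T_+\setminus T_-$. Denote by $\Omega$ the open set of points whose orbit meets both $T_+$ and $M\setminus T_-$. Denote by $\Omega_0$ the open set of points whose orbit meets both $T_-$ and $M\setminus T_+$. Thus $\Omega\setminus\Omega_0$ is the union of the stable and unstable sets of $\Lambda$. We say that $\Lambda$ is {\em admissible} if:
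\begin{itemize}
\item[(a)] $\Omega_0$ is connected and simply connected.
\item[(b)] Near $\Lambda$, $f$ is smoothly conjugate to a product $F'\times\mu\,{\rm Id}_{\R^2}\times P$ with $\mu>1$. For $F'\times\mu\,{\rm Id}_{\R^2}$, the set $\Lambda$ is a positive affine horseshoe with $u\geq15$ and $s\geq16$. For $F'$, its local stable and unstable sets have Hausdorff codimension greater than $2$.
\end{itemize}

Theorem 1 will follow from a more precise statement.

\begin{Thm}
If $\Lambda$ is admissible, then an isotopy with compact support in $\Omega$ changes $f$ into a diffeomorphism that has at most one periodic orbit of each least period in $\Omega$.
\end{Thm}

The combinatorial part of the proof concerns non-invertible maps.

\begin{Thm}
Let $X$ be the one-sided shift on the paths of a graph as above. There exist a smooth map $\bH:\R^{15}\to\R^{15}$, a smooth family $(Y_y)_{y\leq\nu_0}$ of vector fields supported in a fixed compact set, with time-one maps $\Phi_y$ and with $Y_y=0$ for $y\leq0$, and a descending continuation for $(\bH\circ\Phi_y)$, such that:
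\begin{itemize}
\item[1)] the slices lie in a compact set on which $D\bH$ is invertible, and $Y_y$ vanishes on the slice of level $y$;
\item[2)] the initial set is $\{\sum_{k\geq0}\lambda^{-k}p_{e_k}:(e_k)\in X\}$, where $\lambda\geq10$ and the points $p_e$ have norm $\sqrt6$ and mutual distances greater than $6/\lambda$; near this set $\Phi_{\nu_0}$ is linear, $D\bH$ is constant, and $\bH\circ\Phi_{\nu_0}(x)=\lambda(x-p_{e_0})$;
\item[3)] the limit set contains at most one periodic orbit of $\bH$ of each least period.
\end{itemize}
\end{Thm}

In Section 2 we deduce Theorem 2 from Theorem 3, and Theorem 1 from Theorem 2. Theorem 3 is proved in Section 3, which does not use Section 2.

\section{Proof of the Main Theorem.}

\subsection{A slow drift}

Fix smooth functions $\omega,\psi:\R^2\to[0,1]$ of $z=(k,y)$. The function $\omega$ equals $1$ on $\{k\leq0,\ y\geq3\}$ and vanishes outside $\{k<1/4,\ y>2\}$. The function $\psi$ has compact support and equals $1$ on $\Pi=[-2,2]\times[0,4]$. We use the planar vector fields
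\begin{equation}\label{field}
V=(1-\chi\psi)\,(k,-y)+\chi\psi\,(a,\varphi),\qquad a=k(k+1)\big(k-\delta(y)\big)-\omega+b .
\end{equation}
Here $\chi\in[0,1]$ is a constant, and the functions $b,\delta,\varphi$ and their first derivatives are bounded by $1$ on the support of $\psi$. These fields have a common Lipschitz constant. We fix $\tau\in(0,1)$ so that $\tau V$ is always $\frac12$-Lipschitz.

In this subsection $F$ is a diffeomorphism of a manifold $W$, and $\Lambda$ is a compact invariant set satisfying:
\begin{itemize}
\item[$(*)$] every relatively compact full orbit lies in $\Lambda$, and the orbit segments with both ends in a given compact set have relatively compact union.
\end{itemize}
Let $(F_y)_{y\in\R}$ be a smooth family of diffeomorphisms, equal to $F$ outside a compact set $C_0$, with $F_y=F$ for $y\geq\nu_0$, where $\nu_0<1$. Suppose given a descending continuation $S$ with initial set $\Lambda$ and limit set $K$. We add $\Lambda\times[\nu_0,\infty)$ to $S$.

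By $(*)$ there is a compact set $C$ that contains $C_0$, all the slices, and every periodic sequence satisfying $w_{i+1}=F_{s_i}(w_i)$ for some parameters $s_i$. Let $\cN_{-1}$ be the product of a compact neighborhood of $C$ with $[\nu_0,\infty)$. Choose inductively a compact isolating neighborhood $\cN_j$ of $S_j$ in $W\times[\nu_{j+1},\nu_j]$, within distance $2^{-j}$ of $S_j$, whose slice at $\nu_j$ is contained in $\cN_{j-1}$. The set $\cN=\bigcup\cN_j$ is closed in $W\times(0,\infty)$. Its full orbits are those of $S$, and its closure meets the level $0$ in $K\times\{0\}$.

Let $\varepsilon$ be a continuous function on $(0,\infty)$ with $0<\varepsilon(y)\leq y/2$. An {\em $\varepsilon$-cycle} is a periodic sequence $(w_i,y_i)$ in $\cN$ with $w_{i+1}=F_{y_i}(w_i)$ and $|y_{i+1}-y_i|\leq\varepsilon(y_i)$.

\begin{Prop}
There exist $\varepsilon$ and a set $\cN'\subset{\rm int}(\cN)$, closed in $W\times(0,\infty)$ and containing $C\times[1,\infty)$, with the following property. If $y_{i+1}$ is the largest level of an $\varepsilon$-cycle, then $(w_i,y_i)\in\cN'$.
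\end{Prop}

\begin{proof}
Any given open neighborhood of $S$ contains all the $\varepsilon$-cycles if $\varepsilon$ is small enough. Indeed, over a compact interval of levels, the points of $\cN$ outside that neighborhood leave $\cN$ after a bounded number of iterations of $\cF$ or $\cF^{-1}$, and this persists under small errors. The resulting conditions on $\varepsilon$ are locally finite on $(0,\infty)$.

The set $S\setminus{\rm int}(\cN)$ consists of points of lost orbits, and it is compact at each level $\nu_j$. Let $p$ be one of its points, of level $\nu_j$. Take $\nu$ and $\ell$ from (D2), with $\nu\leq\nu_{j-1}$, and extend $\ell$ continuously to $W\times(0,\infty)$. There is $c\in(0,1)$ such that $\ell$ takes values both above and below $c$ on the orbit of $p$. The map $\cF$ sends $S\cap\{y\leq\nu,\ \ell\leq c\}$ into $\{\ell<c\}$. By the first paragraph, if $\varepsilon$ is small enough on $(0,\nu]$, then along an $\varepsilon$-cycle contained in $\{y\leq\nu\}$ the inequality $\ell\leq c$ passes from each point to the next. So it holds always or never. Such a cycle therefore avoids a small open neighborhood $O_p$ of $p$, provided again that $\varepsilon$ is small. We may also assume that $y>\nu_{j+1}$ and $y+\varepsilon(y)\leq\nu$ on $O_p$.

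At each level $\nu_j$, cover $S\setminus{\rm int}(\cN)$ by finitely many sets $O_p$, and let $O$ be the union of all of them. The conditions on $\varepsilon$ coming from $\nu_j$ concern only $(0,\nu_{j-1}]$, so they can all be met. Let $\cN'\subset{\rm int}(\cN)$ be a closed neighborhood of $S\setminus O$ that contains $C\times[1,\infty)$. Decrease $\varepsilon$ so that all cycles lie in $\cN'\cup O$. If $y_{i+1}$ is the largest level of a cycle and $(w_i,y_i)\in O_p$, then the cycle lies in $\{y\leq\nu\}$, which is impossible. Hence $(w_i,y_i)\in\cN'$.
\end{proof}

\begin{Prop}
A compactly supported isotopy changes $F\times P$ into a diffeomorphism of $W\times\R^2$ all of whose periodic orbits have the form $O\times\{(0,0)\}$, where $O\subset K$ is a periodic orbit of $F_0$.
\end{Prop}

\begin{proof}
We choose three smooth functions, in this order.
\begin{itemize}
\item[-] The function $b:W\times\R\to[0,1]$ vanishes exactly on the closed set $\cN'\cup(K\times\{0\})$. It is $C^1$-small, as specified below.
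\item[-] The function $\delta$ is nondecreasing, zero for $y\leq0$, positive for $y>0$ and equal to $1/2$ for $y\geq2$, with $\delta'\leq1$. It is so small on $(0,1]$ that
\begin{equation}\label{kick}
\tau b(w,y)\geq4\delta(y)\quad\text{if }w\in C,\ y>0,\ (w,y)\notin\cN .
\end{equation}
We then decrease $\varepsilon$ so that $\delta(y+\varepsilon(y))\leq2\delta(y)$.
\item[-] The function $\varphi(k,y)$ is positive on $\{y<0\}\cup\{k<\delta(y)/2,\ y<4\}$, negative on $\{y>4\}\cup\{k>\delta(y)/2,\ y>0\}$, and zero elsewhere. It has $C^1$-norm at most $1$, and $|\varphi|\leq\varepsilon(y)$ when $k\geq0$ and $y>0$. A sum of bump functions supported in these two open sets, with small enough coefficients, has these properties.
\end{itemize}
Let $\chi:W\to[0,1]$ be smooth, compactly supported and equal to $1$ on $C$. Let $V_w$ be the field (\ref{field}) formed with $\chi(w)$ and $b(w,y)$. Put $s(z)=1+\psi(z)(y-1)$ and
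\[
\tilde f(w,z)=\big(F_{s(z)}(w),\ z+\tau V_w(z)\big).
\]
Fix $w'=F_{s(z)}(w)$ and regard $w$ as a function of $z$. Then $\chi(w)$ is constant, and $b(w,y)$ has $z$-derivative bounded by $1$ if $b$ is small enough. So the second component of $\tilde f$ is the identity plus a contraction, and $\tilde f$ is a diffeomorphism. Deforming $V_w$ linearly to $(k,-y)$, and then $s$ to $1$, gives a compactly supported isotopy to $F\times P$.

Let $(w_i,k_i,y_i)$ be a periodic orbit. Then $w_i\in C$. The coordinate $k$ increases where $k\geq2$ and decreases where $k\leq-2$. The sets $\{y\geq0\}$ and $\{y\leq4\}$ are forward invariant, and $y$ is strictly monotone on their complements. Hence $(k_i,y_i)\in\Pi$, and
\[
w_{i+1}=F_{y_i}(w_i),\qquad k_{i+1}=k_i+\tau a,\qquad y_{i+1}=y_i+\tau\varphi .
\]
Note that $k+\tau a$ is an increasing function of $k$.

{\em The orbit avoids $\{k<\delta/2,\ y\geq1\}$.} There $b=0$ and $\varphi\geq0$, and $a<0$ at $k=\delta/2$, so the orbit could not leave this set. Then $y$ would be constant, hence equal to $4$. But $a<0$ when $y=4$ and $k<\delta/2$, a contradiction. In particular $\omega=0$ along the orbit.

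{\em We have $k_i\geq0$ for all $i$.} If $k_i\geq0$, then
\begin{equation}\label{low}
k_{i+1}\geq\tau b(w_i,y_i)\geq0 .
\end{equation}
If all the $k_i$ were negative, $y_i$ would be strictly increasing.

{\em The orbit avoids $\{k\geq2\delta,\ k>0\}$.} There $a>0$ and $\varphi\leq0$, so the orbit would stay in this set and $k_i$ would be strictly increasing.

Thus each point of the orbit satisfies either $k=y=0$, or $y>0$ and $0\leq k<2\delta(y)$. Since $\varphi(0,0)=0$, the first case occurs always or never. If it occurs always, then $b(w_i,0)=0$, so $(w_i)$ is a periodic orbit of $F_0$ in $K$.

Suppose it never occurs. By (\ref{low}), $\tau b(w_i,y_i)<2\delta(y_{i+1})\leq4\delta(y_i)$. By (\ref{kick}), the sequence $(w_i,y_i)$ is then an $\varepsilon$-cycle. Let $y_{i+1}$ be its largest level. The signs of $\varphi$ give $k_i\leq\delta(y_i)/2$ and $k_{i+1}\geq\delta(y_{i+1})/2$. On the other hand, Proposition 1 gives $b(w_i,y_i)=0$. Therefore $k_{i+1}<\delta(y_i)/2\leq\delta(y_{i+1})/2$, a contradiction.
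\end{proof}

\subsection{Invariant product neighborhoods}

Let $\Lambda$ be admissible. For $q=2,3,4$, let $P_q$ be the diagonal matrix formed by the last $q$ of the numbers $\mu,\mu,1+\tau,1-\tau$. A {\em product neighborhood of codimension $q$} consists of an invariant open set $\cU$ with $\Lambda\subset\cU\subset\Omega$, a submersion $Z:\cU\to\R^q$, and a smooth retraction $r$ of $\cU$ onto the {\em base} $W=Z^{-1}(0)$. We require that
\[
Z\circ f=P_q\circ Z,\qquad r\circ f=f\circ r,
\]
that $(r,Z)$ be an open embedding in $W\times\R^q$, and that $r$ and $Z$ be the projections given by (b) near $\Lambda$.

\begin{Prop}
There is a product neighborhood of codimension $2$ whose base $W$ has the following properties. The map $F=f|_W$ satisfies $(*)$, and $\Lambda$ has a connected open neighborhood $W_0$ in $W$ such that every loop in $W_0\cup F(W_0)$ is contractible in $W$.
\end{Prop}

\begin{proof}
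The sets $E_n=f^n(T_+)\setminus f^{-n}(T_-)$ form a basis of neighborhoods of $\Lambda$, and an orbit that leaves $E_n$ never returns. An orbit segment with both ends in a given compact subset of $\Omega$ lies in $E_n$, apart from a bounded number of initial and final points. This gives $(*)$ for the base of any product neighborhood, since the base is closed in $\cU$. Moreover, only finitely many iterates of a compact subset of $\Omega_0$ meet a given compact subset of $\Omega$. In particular $\Omega_0/f$ is a manifold.

Let $E'$ be a small open neighborhood of $\Lambda$ which, in the coordinates of (b), is the product of an open set and a cube in $\R^4$. Then $E=\bigcap_{|j|\leq l}f^j(E')$ is the product of an open set and a box. For $l$ large we have $E\subset E_n\subset E'$ for some $n$, so an orbit that leaves $E$ never returns. The two projections therefore extend equivariantly to $\bigcup_jf^j(E)$. The pair of projections remains injective, because neither factor has an orbit that leaves and returns. This is a product neighborhood of codimension $4$.

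We now describe an extension step. Suppose given a product neighborhood of codimension $q\geq3$, a relatively compact open neighborhood $W_1$ of $\Lambda$ in its base $W$, and finitely many spheres of dimension $0$ or $1$ in $W_1$. Use $(r,Z)$ as coordinates, write $Z=(t,Z')$, and put $r'(w,t,Z')=(w,t,0)$. We construct a product neighborhood of codimension $q-1$ whose base contains $W_1\times(-\eta,\eta)$ for some $\eta>0$, and in whose base the spheres are null-homotopic.

By (b), after a small homotopy in $W_1$ the spheres lie in $\Omega_0$ and embed disjointly in $\Omega_0/f$. By (a), each sphere $\Sigma$ bounds a disc $D$ in $\Omega_0$. We take $D$ equal to $\Sigma\times[0,\eta_0)\times\{0\}$ near its boundary. By general position, the discs embed disjointly in $\Omega_0/f$ and, since $q\geq3$, they meet $W$ only along their boundaries.

Near $\partial D$ the coordinates $Z'$ define a $(q-1)$-frame normal to $D$. It extends over $D$, because the Stiefel manifold of $(q-1)$-frames in $\R^{\dim M-\dim D}$ is simply connected. The relative tubular neighborhood theorem then gives a submanifold of codimension $q-1$ containing $D$, with a trivialized tubular neighborhood $\cV_D$ whose projection and fiber coordinates are $r'$ and $Z'$ near $\partial D$. Take the sets $\cV_D$ so thin that all their iterates are pairwise disjoint, and transport their structures equivariantly.

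Let $\cU_\eta$ be the union of the iterates of $W_1\times(-\eta,\eta)^q$, with the structure $(r',Z')$. Only finitely many of these iterates come near $D$. So if $\eta$ and $\cV_D$ are small enough, every fiber of $\cV_D$ that meets $\cU_\eta$ lies in the region near $\partial D$ where the two structures agree. The structures therefore glue on the union of $\cU_\eta$ and the iterates of the sets $\cV_D$. The resulting pair of maps is injective. Indeed, if a point of $\cV_D$ has the same projection as a point of $\cU_\eta$, then its fiber meets $\cU_\eta$, and both points are described by the old coordinates. This completes the step.

Apply the step with $q=4$, to $0$-spheres that join finitely many boxes covering $\Lambda$. In the new base, $\Lambda$ has a connected relatively compact open neighborhood $W_0'$. Let $W_1$ be the interior of a compact connected submanifold, with ${\rm cl}(W_0'\cup f(W_0'))\subset W_1$. Apply the step with $q=3$, to finitely many generators of $\pi_1(W_1)$. Then $W_0=W_0'\times(-\eta/\mu,\eta/\mu)$ has the required property.
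\end{proof}

\subsection{Proof of Theorem 2}

Let $W$, $F$ and $W_0$ be given by Proposition 3, and put $n=\dim W$. The map $Z$ orients $W$. Identify $\R^n$ with an open ball in $W_0$, preserving the orientation.

\begin{Prop}
Let $\bB\subset\R^n$ be a product of closed balls, and let $G:\bB\to\R^n$ be an embedding that preserves the orientation if and only if $F$ does. Suppose that $G$ has a positive affine horseshoe $\Lambda'\subset{\rm int}(\bB)$ with the same graph and the same dimensions $u,s$ as $\Lambda$. Then there is a compactly supported isotopy from $F$ to a diffeomorphism equal to $G$ on $\bB$, together with a continuation from $\Lambda$ to $\Lambda'$.
\end{Prop}

\begin{proof}
Recode so that the boxes of $\Lambda$ lie in $W_0$ and those of $\Lambda'$ lie in ${\rm int}(\bB)$. Since $W_0$ is connected, we can make the two families of parametrized boxes coincide by conjugating $F$ with an isotopy supported in $W_0$.

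Next, the two systems $(\alpha_e^u,\alpha_e^s)$ are joined by a path of such systems. First make the contractions very strong, then move their centers and linear parts, and finally restore their sizes. This is possible because $u,s\geq2$ and corresponding determinants have the same signs. By isotopy extension, this path is realized by composing $F$ on both sides with isotopies supported in $W_0$. Both operations continue the horseshoe. We may thus assume that $F=G$ on the sets $C_e$. The two embeddings $F|_\bB$ and $G$ take values in a connected open set whose loops are contractible in $W$, namely the original $W_0\cup F(W_0)$.

By the disc theorem they are joined by a path of embeddings in this open set. The restriction of the path to $\bigcup C_e$ is a loop of embeddings in $W$. As $n\geq3$, the homotopy class of this loop is determined by the loops of frames traced at the centers of the sets $C_e$. Each of these projects to a contractible loop of $W$, so it comes from $\pi_1(SO(n))$. Our loop is therefore homotopic to a loop which, for some edges $e$, composes $F|_{C_e}$ with a full turn in a $2$-plane of $D^u$, and is constant for the other edges. This is a loop of model maps, so it continues the horseshoe.

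Restriction of embeddings is a fibration \cite{Ce}. Hence some path of embeddings of $\bB$ in $W$, from $F|_\bB$ to $G$, restricts exactly to this loop. Isotopy extension ends the proof.
\end{proof}

Apply Theorem 3 to the graph of $\Lambda$, and let $\mathcal K$ be the compact set of 1). We first make $\bH$ invertible. Let $\rho$ be a smooth function equal to $1$ near $\mathcal K$, with compact support in the set where $D\bH$ is invertible. Let $A(x)$ be a smooth matrix function equal to $D\bH(x)^{-1}$ on that support. On $\R^{15}\times\R^{15}$ define
\begin{align*}
\Theta(x,v)&=\big(\bH(x)+v,\ x\big),\\
\Psi(x,v)&=\Big(x-A(x)v,\ v+\rho(x)\big[\bH(x)-\bH(x-A(x)v)-v\big]\Big).
\end{align*}
The map $\Theta$ is a diffeomorphism. The map $\Psi$ fixes each point $(x,0)$ and has unipotent derivative there. Choose $R$ so that the ball $B_{R/4}$ contains $\mathcal K$ and the supports of the fields $Y_y$. For small $\epsilon>0$, the map $(x,v)\mapsto\Theta(\Psi(x,\epsilon v))$ embeds $B_R\times B_R$. For $x$ near $\mathcal K$ it is
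\begin{equation}\label{ext}
(x,v)\longmapsto\big(\bH(x),\ x-\epsilon A(x)v\big).
\end{equation}
Multiply it by a linear map of $\R^{n-30}$ that expands $u-15$ directions by $\lambda$ and strongly contracts the other $s-15\geq1$. We obtain an embedding $\bG$ of a product $\bB$ of three balls in $\R^n$. Using a reflection in a contracted direction if necessary, we arrange that $\bG$ preserves the orientation if and only if $F$ does.

Regard $Y_y$ as a vector field on $\R^n$, cut off close to the boundaries of the last two balls, and let $\hat\Phi_y$ be its time-one map. In (\ref{ext}) the coordinate $v$ is strongly contracted. So every full orbit of $\bH\circ\Phi_y$ in the slice of level $y$ lifts to exactly one full orbit of $\bG\circ\hat\Phi_y$ with $|v|\leq R/2$ and with the last coordinates small. On this lift $|v|\leq R/3$ and the last coordinates vanish. The lifts form a descending continuation for $(\bG\circ\hat\Phi_y)$, the functions in (D2) being pulled back. Its limit set lies over the limit set of Theorem 3. It contains at most one periodic orbit of each least period, because a periodic orbit of $\bH$ in $\mathcal K$ has a single periodic lift, of the same period.

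Near the initial set, $A$ is constant and $\Phi=\Phi_{\nu_0}$ is linear. Put $Q=(\lambda+\epsilon A)^{-1}\Phi$ and replace $v$ by $v-Qx$. The first two components of $\bG\circ\hat\Phi_{\nu_0}$ become
\[
(x,v)\longmapsto\big(\lambda(x-p_e),\ \lambda Qp_e-\epsilon Av\big).
\]
For small $\epsilon$, the initial set is therefore a positive affine horseshoe which, after recoding, has the same graph as $\Lambda$.

Proposition 4 joins $F$ to a diffeomorphism $F_*$ equal to $\bG\circ\hat\Phi_{\nu_0}$ on $\bB$. Follow this isotopy by the family $F_*\circ\hat\Phi_{\nu_0}^{-1}\circ\hat\Phi_y$. After reparametrizing the levels we are in the situation of Section 2.1. Proposition 2 gives a compactly supported modification of $F\times P$ with at most one periodic orbit of each least period.

Homotheties of $\R^2$ commute with $P$. Conjugating by a small one, we may assume that the whole isotopy is supported in the invariant open set $(r,Z)(\cU)$. We transport it to $\cU$. The set $\Omega\setminus\cU$ is invariant, the map is unchanged on it, and it contains no periodic point. This proves Theorem 2. \hfill$\square$

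\subsection{Proof of Theorem 1}

\begin{Prop}
Let $M$ be as in Theorem 1. Every diffeomorphism $f$ of $M$ is isotopic to one with a filtration whose pieces are two fixed points, some sets without periodic points, and at most $2(m-3)$ admissible sets.
\end{Prop}

\begin{proof}
{\em Step 1.} We repeat the construction of fitted diffeomorphisms, due to Smale and to Shub and Sullivan \cite{SS2}, because we need an explicit local form. Choose a self-indexing Morse function with one minimum, one maximum and no critical point of index $1$ or $m-1$ \cite[Theorem 8.1]{Mi}. Choose a descending gradient-like flow $\phi_t$ given by $(x,v)\mapsto(e^tx,e^{-t}v)$ in positively oriented charts at the critical points. Let $A_u$ be the union of the unstable manifolds of the critical points of index at most $u$. Let $R_u$ be the union of the stable manifolds of those of index at least $u$. The compact sets $A_{u-1}$ and $R_u$ form an attractor-repeller pair.

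After an isotopy, the images under $f$ of the unstable manifolds are transverse to the stable manifolds. Then $f(A_{u-1})\cap R_u=\emptyset$, and $A_u\cap f^{-1}(R_u)$ is a finite set of points $a_e$. Each $a_e$ lies on the unstable manifold of a critical point $i$ of index $u$, and $b_e=f(a_e)$ lies on the stable manifold of a critical point $j$ of index $u$. We regard $e$ as an edge from $i$ to $j$. Composing $f$ on both sides with the flow, we may suppose that $a_e$ and $b_e$ are very close to $i$ and $j$.

Let $2\leq u\leq m-2$. We may compose $f$ on the right with isotopies that preserve the local unstable manifolds of index $u$ and are supported close to them. We may do the same on the left with the stable manifolds. This creates no intersection point and changes nothing for the other indices. In this way we put $a_e$ on the $x_1$-axis and $b_e$ on the $v_1$-axis. A $C^1$-small change makes $f$ affine near $a_e$. By transversality, its linear part is the product of a lower and an upper block triangular matrix. So the same operations reduce $f$ near $a_e$ to
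\[
(x,v)\longmapsto\big(x_1-a_e,\ s_ex_2,\ x_3,\dots;\ v_1+b_e,\ s_0s_ev_2,\ v_3,\dots\big).
\]
Here $s_e=\pm1$, and $s_0=\pm1$ is the degree of $f$.

Choose increasing compact neighborhoods $T_u$ of $A_u$ with $f(T_u)\cap R_{u+1}=\emptyset$. For large $t$ they form a filtration for $\phi_t\circ f$. A point of the $u$-th piece is close to $A_u$, and its image under $f$ is close to $R_u$, so it is close to some $a_e$. The flow segment that follows stays in one chart, because the Morse function varies little along it. Replace $f$ by $\phi_t\circ f$ and put $\mu=e^t$.

The pieces of index $0$ and $m$ are now fixed points, and those of index $1$ and $m-1$ are empty. Near each other nonempty piece $\Lambda_u$, the map is the displayed one followed by $(x,v)\mapsto(\mu x,v/\mu)$. For large $\mu$, the set $\Lambda_u$ is thus an affine horseshoe. It lies in the $(x_1,v_1)$-planes, and its projections to these two axes have Hausdorff dimension less than $1$.

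\smallskip
{\em Step 2.} We use the following local operation. Suppose that near a piece the map is $(p,\zeta)\mapsto(f_0(p),\pm\mu^{\pm1}\zeta)$, with a locally constant sign. Let $(h_s)_{0\leq s\leq1}$ be a compactly supported isotopy starting at the homothety $\mu^{\pm1}$. Replace the second component by $\pm\eta\,h_{\chi(p)}(\zeta/\eta)$, where $\chi$ is a cutoff function equal to $1$ near the piece. For small $\eta$ this change is $C^0$-small. So the filtration persists and the new piece stays near the old one. It lies over the same invariant set of $f_0$, with rescaled fiber maps $\pm h_1$. When a piece splits into an attractor-repeller pair and connecting orbits, we refine the filtration accordingly.

We apply this operation three times to each $\Lambda_u$. The first two applications do not involve $x_1,x_2,v_1,v_2$.

First we move the unstable dimension to $17$ or $18$. If $u<17$, take $2l$ stable coordinates, with $u+2l\in\{17,18\}$, and regard them as $\C^l$. Let $h_1$ map round spheres to round spheres and equal $\mu\,{\rm Id}$ near $0$. Let it have exactly one invariant sphere, which is attracting and on which $h_1$ is multiplication by a unit complex number of infinite order. We obtain a horseshoe and, below it, a piece without periodic points. If $u>18$ we make the inverse construction, and the piece without periodic points lies above the horseshoe.

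Second, near the resulting horseshoe, we change the multipliers of one unstable and one stable coordinate to $1+\tau$ and $1-\tau$, without creating fixed points of the fiber maps.

Third, near this horseshoe, we modify the coordinate $x_2$. We take $h_1$ odd, with exactly three fixed points $0,\pm1$, near which it is affine with slopes $1/\mu$ at $0$ and $\mu$ at $\pm1$. This gives two affine horseshoes. At $0$ the coordinate $x_2$ has become stable, so that horseshoe is positive. At $\pm1$ we use two charts related by $(x_2,v_2)\mapsto(-x_2,-v_2)$. In these charts the signs $s_e$ disappear, so this horseshoe is positive too.

We now have at most $2(m-3)$ horseshoes, of unstable dimensions $16$, $17$ or $18$. Since $m\geq35$, they satisfy (b).

\smallskip
{\em Step 3.} Let $\Lambda$ be one of these horseshoes. The compact set $M\setminus\Omega_0$ is the union of the unstable sets of the pieces at or below $\Lambda$ and the stable sets of the pieces at or above $\Lambda$. We check that all of these have Hausdorff dimension less than $m-2$.

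For the two fixed points and the horseshoes this is clear. Consider a piece without periodic points that comes from $\Lambda_u$ with $u<17$. Its unstable set has dimension less than $18$. Its stable set has dimension less than $m-u+1$, and it occurs only if $\Lambda$ comes from an index smaller than $u$, which forces $u\geq3$. The case $u>18$ is symmetric.

Paths and $2$-discs can be pushed off a compact set of dimension less than $m-2$, since in a chart almost every translate misses it. As $M$ is simply connected, (a) follows.
\end{proof}

We apply Theorem 2 to the admissible pieces one after another, starting from the lowest. We must check that the higher ones remain admissible. After one application the new map is $f'=h\circ f$. Here $h$ is supported in ${\rm int}(f^{-n}(T_+))$ for some $n$, where $T_+$ is the upper trapping region of the piece just treated. Replace $T_+$ and all the larger trapping regions by their images under $f^{-n-1}$. These are trapping regions for both maps, and $f'=f$ outside the smallest of them. So the higher pieces and their germs are unchanged. For each of them, the sequence $f'^j\circ f^{-j}$ is locally eventually constant on the set $\Omega_0$ of $f$, and its limit is a diffeomorphism onto the set $\Omega_0$ of $f'$. Hence (a) is preserved.

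At the end there are at most $2(m-3)+2\leq2m$ periodic orbits of each least period. \hfill$\square$

\section{Proof of Theorem 3.}

\subsection{Some combinatorial lemmas}

We regard the edges of the graph as letters of an alphabet $\{0,\dots,d-1\}$, with $d\geq2$, and put $N=2d$. Consider the one-sided full shift $\sigma$ on the alphabet $(\Z/N\Z)^6$. A point consists of six sequences $R^i=(R^i_k)_{k\geq0}$, called {\em registers}. A {\em block function} is a function with values in $\Z/N\Z$ that depends on finitely many symbols. Evaluating it along the orbit of a point gives a sequence, which can be added to a register.

A {\em gate} adds to one register a block function of the symbols of the other registers at times $0$ and $1$. Gates are automorphisms of the shift, and there are finitely many of them. The next statement is the commutator argument of Ben-Or and Cleve \cite{BC}; for related results on automorphisms of shifts see \cite{Sa}.

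\begin{Prop}
Let $i\in\{1,2,3,4\}$, and let $\phi$ be a block function of the registers in a set $I\subset\{1,2,3,4\}\setminus\{i\}$. The addition of $\phi$ to $R^i$ is a composition of gates that modify only the registers $i,5,6$, and read only these and the registers in $I$.
\end{Prop}

\begin{proof}
Let $\{a,b,c\}=\{i,5,6\}$. For a block function $\alpha$ of the registers in $I$, let $E_{ab}(\alpha,l)$ be the addition of $\alpha\cdot\sigma^lR^b$ to $R^a$. It is a gate if $l=1$ and $\alpha$ depends only on time $0$. Applying in turn
\[
E_{cb}(\alpha',l),\quad E_{ac}(\alpha,1),\quad E_{cb}(-\alpha',l),\quad E_{ac}(-\alpha,1)
\]
gives $E_{ab}(\alpha\cdot(\alpha'\circ\sigma),l+1)$. By induction, $E_{ab}(\alpha,l)$ is a composition of gates whenever $\alpha$ is the indicator function of a cylinder of length $l$. Now add $1$ to $R^5$, apply $E_{i5}(\alpha,l)$, subtract $1$ from $R^5$ and apply $E_{i5}(\alpha,l)^{-1}$. The result is the addition of $\alpha$ to $R^i$. Every block function is a sum of such indicator functions.
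\end{proof}

A {\em tree} is a finite set $\cT$ of words that contains the empty word and is closed under deleting the first letter. A {\em leaf} is a word $xs\notin\cT$, where $x$ is a letter and $s\in\cT$. Let $X(\cT)$ be the set of sequences $(x_k,s_k)_{k\geq0}$ with $(x_k)\in X$, $s_k\in\cT$ and
\[
s_k=\begin{cases}x_ks_{k+1}&\text{if this word belongs to }\cT,\\ \emptyset&\text{if it is a leaf.}\end{cases}
\]
This is a subshift of finite type on which the shift is onto. We call $k$ a {\em marker} if $s_k=\emptyset$. The word $s_k$ is the part of $x$ from time $k$ up to, and excluding, the first marker at or after $k$. The word from a marker up to the next one is a leaf.

Fix a leaf $a$. Put $\kappa_k=0$ if $k$ is not a marker, $\kappa_k=1$ if $k$ is a marker at which the leaf $a$ begins, and $\kappa_k=2$ at the other markers. The following extension doubles the periodic orbit $aaa\cdots$. It is a form of the blowing up of periodic orbits used by Boyle \cite{Bo}.

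\begin{Prop}
The set $\cT'=\cT\cup\cT a$ is a tree. Its leaves are the leaves of $\cT$ other than $a$, and the words $ba$ where $b$ is a leaf of $\cT$. The subshift $X(\cT')$ is identified with the set of sequences $(x_k,s_k,\beta_k)$, where $(x_k,s_k)\in X(\cT)$, $\beta_k=\pm1$ and
\[
\beta_k=\beta_{k+1},\quad-\beta_{k+1},\quad1\qquad\text{according as}\qquad\kappa_k=0,\quad1,\quad2.
\]
\end{Prop}

\begin{proof}
No word of $\cT$ ends in $a$. Let $x$ be a letter and $s\in\cT$. Then $xs\in\cT'$ if and only if $xs\in\cT$ or $xs=a$, and $xsa\in\cT'$ if and only if $xs\in\cT$. This gives the leaves. It also gives the rule, if we write the words $s$ and $sa$ of $\cT'$ as $(s,1)$ and $(s,-1)$.
\end{proof}

Start with $\cT_0=\{\emptyset\}$, and obtain $\cT_{j+1}$ from $\cT_j$ by using a shortest leaf $a_j$. Each step removes one shortest leaf and adds only longer ones, so $|a_j|\to\infty$.

Fix an irrational $\gamma\in(0,1)$. The {\em clock} of a point of $X(\cT)$ is the sequence $t$ defined by $t_k=2$ at the markers and
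\[
t_k=\lfloor(|s_k|+1)\gamma\rfloor-\lfloor|s_k|\gamma\rfloor\in\{0,1\}
\]
elsewhere. The word $s_k$ is determined by boundedly many symbols of $(x,t)$ at times $k$ and later. So the register contents $(x,t,0,0,0,0)$ give an embedding of $X(\cT)$ in the full shift.

\begin{Prop}
A limit of clocks of points of $X(\cT_j)$, with $j\to\infty$, is not periodic.
\end{Prop}

\begin{proof}
The limit contains the symbol $2$ at most once, so if it is periodic it contains no $2$. Then the sum of its first $l$ terms is a telescoping sum, which differs from $l\gamma$ by less than $1$. This is impossible for a periodic sequence of integers.
\end{proof}

\subsection{A finite family of paths}

We use the following criterion.

\begin{Prop}
Let $\Sigma$ be a one-sided subshift of finite type on which $\sigma$ is onto, and let $(H_\theta)_{0\leq\theta\leq1}$ be a smooth family of maps of a Euclidean space. Let $\pi_\theta$ be a continuous family of embeddings of $\Sigma$ such that $H_\theta\circ\pi_\theta=\pi_\theta\circ\sigma$ and $\|(DH_\theta)^{-1}\|\leq1/2$ on $\pi_\theta(\Sigma)$. Then the sets $\pi_\theta(\Sigma)$ form a continuation.
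\end{Prop}

\begin{proof}
An orbit that stays close to $\pi_\theta(\Sigma)$ is close to the image of a pseudo-orbit of $\Sigma$. As $\Sigma$ is of finite type, it is close to the image of a true orbit, uniformly in $\theta$. By expansion the two orbits coincide.
\end{proof}

Write $\zeta^s=e^{2\pi{\rm i}s/N}$ for real $s$. Choose $\rho>0$ so that the closed discs of radius $3\rho$ about the $N$-th roots of unity are disjoint, and choose $\lambda\geq10$ with $3/\lambda<\rho$. Let $J:\C\to\C$ be smooth, equal to $1$ on the disc $D(1,\rho)$, with $J(\zeta u)=\zeta J(u)$. Put
\[
g(u)=\lambda(u-J(u)),\qquad G=g\times\dots\times g:\C^6\to\C^6,\qquad\pi(R)=\sum_{k\geq0}\lambda^{-k}\zeta^{R_k}.
\]
The coordinates $u_i=\pi(R^i)$ conjugate the full shift to $G$ on a Cantor set. We identify subshifts with their images. Note that if two maps of $\C^6$ agree near an isolated invariant set, the straight segment between them continues that set without moving it.

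\medskip
{\em Gates as loops.} Blanchard, Devaney and Keen \cite{BDK} realized automorphisms of one-sided shifts by loops of maps. For a gate this can be done explicitly. Suppose that it adds $\phi\in\{0,\dots,N-1\}$ to $R^i$. Take a smooth partition of unity $(\chi_l)$, depending only on the coordinates of the registers read by $\phi$, with $\chi_l=1$ near the part of the Cantor set where $\phi=l$. For $0\leq\theta\leq1$, replace $J(u_i)$ in the $i$-th component of $G$ by
\[
\sum_l\chi_l\;\zeta^{\theta l}J(\zeta^{-\theta l}u_i).
\]
This is a loop of maps based at $G$. The conjugacy with the shift persists, with $u_i=\sum_k\lambda^{-k}\zeta^{R^i_k+\theta\phi_k}$ and the other coordinates unchanged. Near the Cantor set the derivative is $\lambda\,{\rm Id}$. By Proposition 9, the loop continues every subshift of finite type on which $\sigma$ is onto to its image under the gate.

\medskip
{\em The doubling cycle.} Write $\xi=u_4$. Fix a smooth partition of unity $(\chi'_0,\chi'_1,\chi'_2)$ on $\C$ with $\chi'_\kappa=1$ on $D(\zeta^\kappa,\rho)$. To a triple $(g_0,g_1,g_2)$ of smooth maps of $\C$ we associate the map obtained from $G$ by replacing its fourth component with $\sum_\kappa\chi'_\kappa(u_3)g_\kappa(\xi)$. Thus the current symbol of $R^3$ selects the map applied to $\xi$.

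Let $h$ be an odd diffeomorphism of $\R$ such that $h(s)=s/2$ near $0$, $0<h(s)<s$ on $(0,1)$, and $h(s)=1+\lambda(s-1)$ for $s\geq1-1/(2\lambda)$. Let $G^*$ be the map associated with
\[
g_0^*(\xi)=h({\rm Re}\,\xi)+{\rm i}\lambda\,{\rm Im}\,\xi,\qquad g_1^*=-g_0^*,\qquad g_2^*(\xi)=1+\lambda(\xi-1).
\]
We define one arc from $G$ to $G^*$ and another from $G^*$ to $G$. {\em Neither arc depends on $\cT$ or on $a$.} We describe their effect on $X(\cT)$, embedded with register contents $(x,t,\kappa,0,0,0)$.

The first arc begins with the segment from $(g,g,g)$ to the triple whose three maps are $\xi\mapsto\lambda(\xi-1)$. Nothing changes near our set. The arc then passes through triples of complex affine maps, with multipliers of modulus $\lambda$, to $(\lambda\xi,-\lambda\xi,g_2^*)$. It ends with the segment to $(g_0^*,g_1^*,g_2^*)$. On the last two parts, the fiber maps are diffeomorphisms that at least double $|\xi|$ outside a fixed disc. So the bounded full orbits over $X(\cT)$ form a continuation. We call its final slice $S^*$.

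For the second arc, choose a smooth family of triples, $0\leq\theta\leq1$, given on the discs $D(\beta,\rho)$, $\beta=\pm1$, by
\begin{gather*}
g_0(\xi)=(1-\theta)\beta+\lambda(\xi-\beta),\qquad g_1(\xi)=-(1-\theta)\beta+\lambda e^{{\rm i}\pi(1-\theta)}(\xi-\beta),\\
g_2(\xi)=(1-\theta)+\lambda(\xi-\beta).
\end{gather*}
Their inverse branches contract the disc $|\xi|\leq2$ into $D(\beta,\rho)$. Hence every point $(x_k,s_k,\beta_k)$ of $X(\cT')$ determines a unique orbit with $\xi_k\in D(\beta_k,\rho)$, and Proposition 9 gives a continuation.

At $\theta=0$, the rule of Proposition 7 shows that $\xi_k\in[-1,1]$, that $|\xi_k-\beta_k|\leq2/\lambda$, and that $|\xi_k-\beta_k|\leq2/\lambda^2$ when $\kappa_k\neq2$. So the map agrees with $G^*$ near this copy $X'$ of $X(\cT')$, and $X'\subset S^*$. At $\theta=1$ the map agrees with $G$ near the continued set. Its register contents are $(x,t,\kappa,\beta,0,0)$, where $\beta=1$ and $\beta=-1$ are written as the symbols $0$ and $N/2$. The second arc is this family, with a segment added at each end.

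If $aaa\cdots$ belongs to $X$, let $O_a\subset S^*$ be the periodic orbit on which all leaves are $a$ and $\xi=0$. Otherwise put $O_a=\emptyset$. This orbit is hyperbolic, hence isolated, and it is disjoint from $X'$.

\begin{Prop}
On $S^*$, the function $\ell=\min(2|\xi|,1)$ satisfies $\ell\circ G^*\leq\ell$, with strict inequality where $0<\ell<1$. It equals $1$ on $X'$ and $0$ on $O_a$. It is not constant on any full orbit that is not contained in $X'\cup O_a$.
\end{Prop}

\begin{proof}
All three fiber maps multiply $|{\rm Im}\,\xi|$ by $\lambda$, and send to infinity the orbits with $|{\rm Re}\,\xi|>1$. So $\xi\in[-1,1]$ on $S^*$. It follows that $\xi_k\in[1-2/\lambda,1]$ when $\kappa_k=2$. When $\kappa_k\neq2$ we have $|\xi_{k+1}|=h(|\xi_k|)$. This proves the first two assertions.

Consider a full orbit. Suppose that $\kappa_k=2$ for arbitrarily large $k$. Going backward from these times we use only the affine inverse branches that define $X'$, so the orbit lies in $X'$. The same is true if $|\xi_k|=1$ for all large $k$. In the remaining case $\kappa_k\neq2$ and $|\xi_k|<1$ for all large $k$, so $\xi_k\to0$. If $\ell$ is constant, then $\xi_k=0$ and $\kappa_k\neq2$ for all $k\in\Z$, and the orbit is $O_a$.
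\end{proof}

Finally, each gate that involves only the registers $1,2,5,6$ also gives, by the same formula, a loop based at $G^*$. These loops continue $O_a$ and its images, since $R^3$ and the hyperbolic fiber maps near $\xi=0$ do not change. On $O_a$ the sequence $x$ is a block function of the clock. By Proposition 6, a succession of these loops erases $R^1$ without ever modifying $R^2$. The resulting orbit has $R^1=R^5=R^6=0$ and $\xi=0$, and its registers $R^2,R^3$ depend only on $n=|a|$. We call it $O(n)$. It has least period $n$, and {\em it is the same for all $\cT$ and all leaves $a$ of length $n$}.

\subsection{The descending continuation}

We have defined finitely many paths of maps: a cycle through $G$ and $G^*$, and loops at these two vertices. Embed this planar graph smoothly in $\R^2$, with $G$ at the origin, and parametrize the paths so that they are constant near the vertices. Extend them to a smooth family $(H_c)_{c\in\R^2}$ of maps of $\C^6$, constant near each vertex. On $\R^{15}=\C^6\times\R^2\times\R$ put
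\[
\bH(u,c,p)=(H_c(u),c,p).
\]

Choose levels $\nu_0>\nu_1>\cdots$ tending to $0$. We construct a {\em main component} and a sequence of {\em periodic components}. Each follows its own smooth path $(c(y),p(y))$, with $c(y)$ in the graph, and is continued along that path as in Section 3.2.

The main component has $p=0$. At the level $\nu_0$ it is $X(\cT_0)=X$, at the vertex $G$. It is transformed from $X(\cT_j)$ into $X(\cT_{j+1})$ as follows. We list the first four registers, and write $t$ and $t'$ for the clocks of $\cT_j$ and $\cT_{j+1}$.
\begin{itemize}
\item[-] Gates change $(x,t,0,0)$ into $(x,t,\kappa,0)$, where $\kappa$ is defined by the leaf $a_j$.
\item[-] The first arc continues this set to $S^*$. We reach $G^*$ before the level $\nu_{j+1}$ and stay there for $y$ near $\nu_{j+1}$.
\item[-] At the level $\nu_{j+1}$ we keep only $X'$, which remains the main component, and $O_{a_j}$, which becomes the $j$-th periodic component if it is nonempty.
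\item[-] The second arc takes $X'$ to $(x,t,\kappa,\beta)$, and then gates perform
\begin{align*}
(x,t,\kappa,\beta)&\to(x,t,0,\beta)\to(x,t,t',\beta)\to(x,t,t',0)\\
&\to(x,t',t',0)\to(x,t',0,0).
\end{align*}
\end{itemize}
Each change made by gates adds to one register a block function of the other three, so Proposition 6 applies. Observe that at every moment, including along the loops, one of the coordinates $u_2,u_3$ is exactly $\pi(t)$ or $\pi(t')$.

The $j$-th periodic component has $p=0$ for $y$ near $\nu_{j+1}$. Before it or the main component leaves $G^*$, we move its last coordinate within $[0,2^{-j}y]$ to $p=2^{-j}y$, and we keep this formula from then on. The component then follows the loops that carry it to $O(|a_j|)$. It arrives before the level $\nu_{j+2}$ and remains at $G^*$ forever. The coordinate $p$ keeps all the components disjoint.

Let $S\subset\R^{15}\times(0,\nu_0]$ be the union of the components. It is bounded, and only finitely many components are present over each compact interval of levels. A partition of unity gives a smooth family of vector fields $Y'_y$, $0<y\leq\nu_0$, supported in a fixed compact set, which near each component is
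\[
\big(0,\ c-c(y),\ p-p(y)\big).
\]
These prescriptions agree near the levels $\nu_j$, where the components branch. Put $Y_y=\eta(y)Y'_y$, where $\eta$ is smooth, positive and equal to $\log\lambda$ near $\nu_0$. All derivatives of $Y'$ are bounded over compact intervals of levels. So we can make $\eta$ and its derivatives decrease so fast at $0$ that $Y_y$ extends smoothly by zero to $y\leq0$.

Near a component, $\bH\circ\Phi_y$ multiplies $(c-c(y),p-p(y))$ by $e^{\eta(y)}>1$. A full orbit that stays near the component therefore has $(c,p)=(c(y),p(y))$, and it is an orbit of $H_{c(y)}$. Thus we have a continuation over each interval $[\nu_{j+1},\nu_j]$, and (D1) holds.

To obtain (D2) at $\nu_{j+1}$, take $\nu$ slightly larger than $\nu_{j+1}$. Define $\ell$ by Proposition 10 on the main component at the levels $[\nu_{j+1},\nu]$, by $0$ on the $j$-th periodic component, and by $1$ on the rest of $S\cap\{y\leq\nu\}$. Proposition 10 shows that $\ell$ is continuous and has the required properties.

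It remains to verify 1), 2) and 3). On all the sets used, $DH_c$ is block diagonal with uniformly bounded inverse, so 1) holds for the closure of the union of the slices. The clock of $\cT_0$ is constantly $2$, so 2) holds with $p_e=(\zeta^e,\zeta^2,1,1,1,1;0,0)$.

For 3), let $q$ be a periodic point of $\bH$ that is a limit of points $q_n$ of slices whose levels tend to $0$. If infinitely many $q_n$ belong to one periodic component, then $q$ lies on an orbit $O(l)$, with $c$ at the vertex $G^*$ and $p=0$. There is only one such orbit of each least period.

Otherwise, after passing to a subsequence, there is $i\in\{2,3\}$ such that the coordinate $u_i$ of the $k$-th iterate of $q_n$ is $\pi(\sigma^kt^{(n)})$ for all $k\geq0$. Here $t^{(n)}$ is a clock of $\cT_{j_n}$, with $j_n\to\infty$. We may assume that $t^{(n)}$ converges to a sequence $t$. As $\Phi_y$ tends to the identity, the coordinate $u_i$ of $\bH^k(q)$ is $\pi(\sigma^kt)$. Since $\pi$ is injective, $t$ is periodic, which contradicts Proposition 8. \hfill$\square$

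\medskip
{\bf Remark 1.} Let $f$ be as in Corollary 1, and let $n$ be prime. By \cite{SS1}, the contribution of the fixed points of $f$ to $L(f^n)$ is bounded independently of $n$. The rest is carried by at most $72$ orbits of period $n$, so one of them has exponentially large index. The indices of the iterates are thus bounded at each periodic point, but with a bound that grows exponentially with the period.

\medskip
{\bf Remark 2.} Simple connectivity cannot be omitted from Theorem 1: on a torus, Nielsen theory gives $N_n(f)\geq|L(f^n)|$. The bound $m\geq35$ comes from the number of coordinates used, and we have not tried to reduce it. The construction uses flat functions in an essential way, and says nothing about real analytic diffeomorphisms.

\end{document}
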